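# Freezing and localization of a Brownian particle in the planar free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the scaling limit of a Brownian particle with drift $\gamma\nabla h$, where $h$ is a planar Gaussian free field with a short-distance cutoff, at the critical point $\gamma=2$ and in the whole glassy phase $\gamma>2$. The limit is a Feller diffusion, defined from all starting points at once and reversible for the critical or supercritical multiplicative chaos. The displacement at time $t$ is of order $t^{1/4}(\log t)^{1/8}$ for $\gamma=2$ and $t^{1/(2\gamma)}(\log t)^{3/8}$ for $\gamma>2$. In the glassy phase the limit has continuous paths but purely atomic transition probabilities. We also prove that the quenched law of the particle concentrates on boundedly many unit squares if and only if $\gamma>2$.

## 1. Introduction

A basic problem in the theory of disordered media is to describe the long-time behavior of
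$$dY_t=\gamma\nabla h(Y_t)\,dt+\sqrt2\,dB_t,\tag{1.1}$$
where $h$ is smooth at scale one and is a planar Gaussian free field at large scales. Formally, the scaling limit has generator $e^{-\gamma h}\nabla\cdot(e^{\gamma h}\nabla)$ with no cutoff. The exponential of a distribution occurs here twice, as a reversible measure and as a conductivity. The first occurrence is covered by multiplicative chaos: see [Kah] for $\gamma<2$, [DRSV1, DRSV2] for $\gamma=2$, and [MRV] for $\gamma>2$, where the measure becomes purely atomic.

Less is known about the dynamics. For the lattice analogue of (1.1), Biskup, Ding and Goswami [BDG] computed the exponent of the expected exit time for every $\gamma$, and posed the problem of the scaling limit. Ding and Wang [DW] proved tightness for a regularized lattice model at small $\gamma$. Armstrong, Bou-Rabee and Kuusi [ABK] constructed the scaling limit of the diffusion in every dimension $d\ge2$, at weak disorder. To our knowledge, no scaling limit has been obtained at or beyond the transition. We obtain one here. Set
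$$(\alpha,\beta)=\begin{cases}(2+\gamma^2/2,\ 0),&\gamma<2,\\ (4,\ 1/2),&\gamma=2,\\ (2\gamma,\ 3\gamma/4),&\gamma>2,\end{cases}\qquad T_\varepsilon=\varepsilon^{-\alpha}\Big(1+\log\frac1\varepsilon\Big)^{-\beta}.\tag{1.2}$$
We show that $\varepsilon Y_{tT_\varepsilon}$ converges to a diffusion (Theorem 2.15), and that the particle localizes exactly when $\gamma>2$ (Theorem 2.16). Our interest is in $\gamma\ge2$, but the proofs cover every $\gamma>0$. We work in the continuum with a fixed white-noise cutoff. We do not treat the lattice walk or compare different cutoffs.

The method comes from the construction of Liouville Brownian motion by Garban, Rhodes and Vargas [GRV]. They bound the chaos mass of all small balls, deduce that the potentials of the regularized measures converge uniformly, and obtain the process from every starting point. For Brownian motion this scheme is already delicate at $\gamma=2$ [RV], and it fails for $\gamma>2$, since an atom has infinite potential. The corresponding trap model converges instead to a jump process [CGL].

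For (1.1) the scheme can be recovered, because a heavy ball is also a good conductor. The large scales of the field cancel in the product of the mass of a ball and the resistance around it. This product obeys a uniform power bound in all three phases.

We also need the energies $\int e^{\gamma h}|\nabla u|^2$ to converge at strong disorder, and we prove this in full. That part uses planar duality as in [BDG], the conformal crossing argument of [DF, DDDF], and hypercontractive variance bounds [Ch]. Uniqueness follows the strategy of Gwynne and Miller [GM], in which an optimal comparison constant is improved by Cameron–Martin shifts. Uniform convergence is used for degenerate planar energies in [BC].

The freezing of the exponent $\alpha$ was predicted by Castillo and Le Doussal [CLD]. For $\gamma>2$ our limit is a planar counterpart of the singular diffusion of Fontes, Isopi and Newman [FIN]. The localization is of the kind found on the line in [Go, FIN].

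## 2. The particle on the plane

We first collect estimates on the chaos and on capacities. We then construct the limiting energy, estimate potentials, and define the process.

### 2.1. Notation and planar estimates

**The field.** Fix $\gamma>0$ and a smooth radial $\rho\ge0$ supported in $B(0,1/2)$, with $\int\rho^2=1$. Let $W$ be a white noise on $\mathbb R^2\times(0,\infty)$, and set
$$X_{\varepsilon,r}(x)=\int_{\varepsilon<s<r}\rho\Big(\frac{x-y}s\Big)\frac{W(dy,ds)}{s^{3/2}},\qquad h(x)=\int_{s>1}\Big[\rho\Big(\frac{x-y}s\Big)-\rho\Big(\frac{y}s\Big)\Big]\frac{W(dy,ds)}{s^{3/2}}.$$
This $h$ is the potential in (1.1). Write $X_\varepsilon=X_{\varepsilon,1}$ and $a_\varepsilon=e^{\gamma X_\varepsilon}$.

The field $X_{\varepsilon,r}$ vanishes if $r\le\varepsilon$. Otherwise it is smooth, has variance $\log(r/\varepsilon)$ and range of dependence $r$, and $X_{\varepsilon,r}(r\,\cdot)$ has the law of $X_{\varepsilon/r}$. We call it the *fine field* at scale $r$. Modulo constants, $h(\cdot/\varepsilon)$ has the law of $X_\varepsilon+h$, which converges to the whole-plane free field. Tightness always refers to $\varepsilon\in(0,1]$.

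**Capacities.** For smooth $a>0$, put $E_a(u;V)=\int_Va|\nabla u|^2$, omitting $V$ when it is the plane. Functions are continuous and locally $H^1$ when this energy is used.

A *condenser* $K=(K_0,K_1)$ is a pair of disjoint closed sets, its plates. Here $K_1$ is a nonempty finite union of closed rational discs, and $K_0$ is the complement of an open rational disc together with finitely many closed rational discs. The *potential* $u$ minimizes $E_a$ subject to $u=i$ on $K_i$. Its energy is $\operatorname{Cap}_a(K)$, and its energy on $\{s<u<t\}$ is $(t-s)\operatorname{Cap}_a(K)$.

Let $\mathsf C_a(x,r)$ be the capacity of $\bar B(x,r)$ in $B(x,2r)$, and set
$$\mathsf R_a(x,r)=\mathsf C_{1/a}(x,r),\qquad q_a(x,r)=\mathsf R_a(x,r)\big(\mathsf C_a(x,r)+\mathsf C_a(x,2r)\big).$$
Suppose that $K_1\subset U\subset K_0^c$, that discs $B(x_i,r_i)$ cover $\partial U$, and that their doubles avoid $K_0$. The maximum of $1_U$ and their potentials shows that
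$$\operatorname{Cap}_a(K)\le\sum_i\mathsf C_a(x_i,r_i).\tag{2.1}$$

We also use classical planar duality. Let $w$ be the $a$-potential between the left and right sides of a square, with energy $\mathsf c$. Then $a\nabla w=\mathsf c\nabla^\perp w^*$, where $w^*$ is the $(1/a)$-potential between the other two sides, with energy $1/\mathsf c$. The same holds in a disc with four marked arcs.

**Oscillations.** Let $\Omega$ be the plane, or a closed square of side greater than $4r$ with $x\in\partial\Omega$. Write $B_j=\bar B(x,jr)\cap\Omega$ and $A=B_2\setminus B_1$. A set *crosses* $A$ if it contains a connected subset of $\Omega$ meeting both $B_1$ and $\Omega\setminus B(x,2r)$. Call $u$ *tame at* $(x,r)$ if:

- (a) for every value $t$ of $u$ on $B_1$, both $\{u\ge t\}$ and $\{u\le t\}$ cross $A$;
- (b) for one such value $t_0$, we have $\int_\Omega a\nabla u\cdot\nabla(\chi F(u))=0$ whenever $\chi\in C_c^\infty(B(x,4r))$ and $F$ is Lipschitz with $F(t_0)=0$.

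By the maximum principle, a solution of $\nabla\cdot a\nabla u=0$ in $B(x,4r)$ is tame, with any $t_0$. A condenser potential satisfies (a) for all small $r$. It is then tame unless the distance from $x$ to the plates lies in $(r,4r)$. The same is true of a solution vanishing on the boundary of a disc and extended by zero outside it. The potential of a square is tame at points of its two Dirichlet sides.

**Lemma 2.1.**

1. If $s<t$ and both $\{u\le s\}$ and $\{u\ge t\}$ cross $A$, then $(t-s)^2\le\mathsf R_a(x,r)E_a(u;A)$.
2. If $u$ is tame, then $E_a(u;B_1)\le(\mathsf C_a(x,r)\mathsf R_a(x,r))^{1/2}E_a(u;A)$.
3. If $u$ is tame and nonnegative on $B_4$, then $u\ge t_0e^{-2\sqrt q}$ on $B_1$, where $q=q_a(x,r)$. Hence every tame $u$ satisfies $\operatorname{osc}_{B_1}u\le(1-\frac12e^{-2\sqrt q})\operatorname{osc}_{B_4}u$.

*Proof.* Let $\chi$ be a smooth cutoff between $\bar B(x,r)$ and $B(x,2r)$. Each level set of $\chi$ separates the connected sets $B_1$ and $\Omega\setminus B(x,2r)$. Since $\Omega$ is simply connected, one of its components does so, and this component meets both crossing sets. The coarea formula gives $t-s\le\int_A|\nabla u||\nabla\chi|$. Cauchy–Schwarz proves item 1.

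For item 2, apply (b) with $F(u)+t_0$ equal to $u$ truncated to its range on $B_1$. This gives
$$E_a(u;B_1)\le\operatorname{osc}_{B_1}u\cdot(\mathsf C_a(x,r)E_a(u;A))^{1/2},$$
and item 1 concludes.

For item 3 we may assume $u>0$. Test with $\chi^2(1/u-1/t_0)_+$, where $\chi$ is now a cutoff between the radii $2r$ and $4r$. We get $E_a(\log(u\wedge t_0);B_2)\le4\mathsf C_a(x,2r)$, and item 1 gives the lower bound. Apply it to $u-\min_{B_4}u$ or to $\max_{B_4}u-u$ to get the last assertion. ∎

### 2.2. Multiplicative chaos in the three phases

Let $n(\varepsilon)=\varepsilon^{-2}/T_\varepsilon$ and $M_\varepsilon=n(\varepsilon)a_\varepsilon\,dx$. For $\varepsilon\le r\le1$,
$$r^\alpha\le\frac{r^2n(\varepsilon)}{n(\varepsilon/r)}\le r^\alpha\Big(1+\log\frac1r\Big)^\beta,\tag{2.2}$$
and the middle term tends to $r^\alpha$ as $\varepsilon\to0$.

The covariance of $X_\varepsilon$ is $\int_1^{1/\varepsilon}(\rho*\rho)(u(x-y))\,du/u$, so the following results apply.

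**Theorem 2.2** ([Kah, DRSV1, DRSV2, MRV]). For $\gamma\le2$, $M_\varepsilon$ converges vaguely in probability to a Radon measure $M$ with full support and no atoms. Denote it by $M^{\rm crit}$ when $\gamma=2$. For $\gamma>2$, $M_\varepsilon$ converges in law to the purely atomic measure $M$ of full support defined by
$$\mathbb E[e^{-M(\varphi)}\mid W]=\exp\Big(-c_\gamma\int\varphi^{2/\gamma}\,dM^{\rm crit}\Big),\qquad 0\le\varphi\in C_c(\mathbb R^2),$$
for a constant $c_\gamma>0$.

The last convergence holds jointly with $W$ (see also [BH]). To see this, condition on the noise at scales $s>r$ and apply the theorem to the rescaled fine field. The test function is multiplied by $r^\alpha e^{\gamma X_r}$, whose power $2/\gamma$ is $r^4e^{2X_r}$. This factor turns the critical measure of the fine field into $M^{\rm crit}$. So the convergence is joint with the noise above scale $r$, and $r$ is arbitrary.

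We need two consequences of the tightness of $M_\varepsilon$.

**Lemma 2.3.** There is $p>2/\alpha$ such that $\sup_\varepsilon\mathbb E[M_\varepsilon([0,1]^2)^p]<\infty$.

*Proof.* Put $Z_\varepsilon=M_\varepsilon([0,1]^2)$, and choose $L$ with $\mathbb P(Z_\varepsilon\ge L)\le1/4$ for all $\varepsilon$. Fix a small $\theta>0$. Let $1/r$ be a large integer and $t=\log(1/r)$.

With probability at least $3/4$, the subcritical measure $r^{\theta^2/2}e^{\theta X_r}dx$ gives $[0,1]^2$ mass at least $c$. By Girsanov's theorem, the expected mass of $\{|X_r-\theta t|>\theta t/2\}$ tends to zero. Off that set the density is at most $r^{-\theta^2}$. Also $r\sup_{[0,1]^2}|\nabla X_r|=o(t)$ in probability, by Gaussian tails.

Thus, with probability at least $1/2$, there are $N\ge c'r^{\theta^2-2}$ squares of side $r$, at mutual distance at least $r$, on which $X_r\ge\theta t/4$. On this event, (2.2) shows that $Z_{r\varepsilon}$ is at least $r^{\alpha-\gamma\theta/4}$ times the maximum of $N$ conditionally independent copies of $Z_\varepsilon$. The choice of $L$ forces
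$$\mathbb P(Z_\varepsilon\ge Lr^{\gamma\theta/4-\alpha})\le Cr^{2-\theta^2}.$$
For small $\theta$ we have $(2-\theta^2)/(\alpha-\gamma\theta/4)>2/\alpha$. ∎

**Lemma 2.4.** Let $\gamma>2$ and let $S$ be bounded. Let $U_{\varepsilon,\delta}$ be the union of the squares of the $\varepsilon$-grid that meet $S$ and have $M_\varepsilon$-mass at most $\delta$. For each $\eta>0$,
$$\lim_{\delta\to0}\sup_\varepsilon\mathbb P\big(M_\varepsilon(U_{\varepsilon,\delta})>\eta\big)=0.$$

*Proof.* Write $U=U_{\varepsilon,\delta}$ and fix $N>1$. Given $X_\varepsilon$, the variable $M_{\varepsilon/N}(U)$ has mean $mM_\varepsilon(U)$, where
$$m=N^{\gamma^2/2}\,n(\varepsilon/N)/n(\varepsilon)\ge N^{(\gamma-2)^2/2}.$$
By finite range, its conditional variance is at most $9\delta m^2N^{\gamma^2}M_\varepsilon(U)$. If $\delta\le\eta N^{-\gamma^2}/72$, Chebyshev's inequality gives
$$\mathbb P(M_\varepsilon(U)>\eta)\le2\,\mathbb P\big(M_{\varepsilon/N}(U)\ge\eta N^{(\gamma-2)^2/2}/2\big).$$
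By tightness, the right side is uniformly small for large $N$. ∎

### 2.3. Good scales and moments of capacities

Let $r_k=100^{-k}$, and let $z_k(x)$ be a nearest point to $x$ in $r_k\mathbb Z^2$. An event is *local at* $(z,k)$ if it is determined by $W$ on
$$\{(y,s):s<r_k,\ 2r_k\le|y-z|\le98r_k\}.$$

**Lemma 2.5.** For each $A\ge1$ there are $p>0$ and $H<\infty$ with the following property. Let $\varepsilon\in[0,1]$, and let $\mathcal A(z,k)$ be local events of probability at least $1-p$. Call $(z,k)$ *good* if $\mathcal A(z,k)$ holds and $r_k|\nabla X_{r_k\vee\varepsilon}|\le H$ on $B(z,100r_k)$.

For bounded $S$ there is a random $N_0$, with $\mathbb P(N_0>N)\le C_Se^{-AN}$, such that for all $x\in S$ and $N\ge N_0$, at least $9N/10$ of the pairs $(z_k(x),k)$, $1\le k\le N$, are good.

*Proof.* There are at most $C_SC^N$ sequences $(z_k(x))_{k\le N}$. Fix one. Its events depend on disjoint parts of the noise, so more than $N/20$ of them fail with probability at most $2^Np^{N/20}$.

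The variables $G_j=r_j\sup_{B(z_j,200r_j)}|\nabla X_{r_j\vee\varepsilon,r_{j-1}}|$ are independent, with $\mathbb Ee^{G_j}\le C$. Moreover,
$$\sum_{k\le N}r_k\sup_{B(z_k,100r_k)}|\nabla X_{r_k\vee\varepsilon}|\le2\sum_{j\le N}G_j.$$
Hence more than $N/20$ gradient conditions fail with probability at most $C^Ne^{-HN/40}$. Take $p$ small and $H$ large, and sum these bounds. ∎

The next lemma is proved in Appendix A.

**Lemma 2.6.** There are $c,C>0$ such that $\mathbb P(\mathsf C_{a_\varepsilon}(0,1)\le C)\ge c$ for all $\varepsilon$.

**Proposition 2.7.** All positive moments of $\mathsf C_{a_\varepsilon}(0,1)$ and $\mathsf R_{a_\varepsilon}(0,1)$ are bounded in $\varepsilon$. For each condenser $K$, the family $\log\operatorname{Cap}_{a_\varepsilon}(K)$ is relatively compact in $L^2(\mathbb P)$.

*Proof.* The first two variables have the same law. Let $F_\varepsilon=\log\mathsf C_{a_\varepsilon}(0,1)$. Let $\nu$ be the measure $a_\varepsilon|\nabla u|^2dx$ of the corresponding potential, normalized to mass one. Differentiating the minimum gives the Malliavin derivative
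$$DF_\varepsilon(y,s)=\gamma s^{-3/2}g(y,s)1_{\varepsilon<s<1},\qquad g(y,s)=\int\rho\Big(\frac{x-y}s\Big)\nu(dx).\tag{2.3}$$
In particular, $V=\sup_{\varepsilon'\in[\varepsilon,1]}\operatorname{Var}F_{\varepsilon'}$ is finite. Lemma 2.6 gives $\mathbb EF_{\varepsilon'}\le C(1+\sqrt V)$ in this range.

*Decay of the energy.* Apply Lemma 2.5 with $A=1$ to the event that the fine field satisfies $\mathsf C(z',r_k),\mathsf R(z',r_k)\le\Lambda$ at every grid point with $5r_k\le|z'-z|\le95r_k$. By Chebyshev's inequality we may take $\log\Lambda=C(1+\sqrt V)$.

At a good scale, the value of $X_{r_k\vee\varepsilon}$ cancels in $q$, up to its bounded oscillation. So (2.1) gives
$$q_{a_\varepsilon}(x,10r_k)+q_{1/a_\varepsilon}(x,10r_k)\le C\Lambda^2.\tag{2.4}$$
By Lemma 2.1(2), at each good scale but one we have $\nu(B(x,10r_k))\le(1-c/\Lambda)\nu(B(x,20r_k))$. Therefore
$$\mathbb E\sup_x\nu(B(x,s))\le Cs^\vartheta,\qquad\vartheta=c/\Lambda.\tag{2.5}$$

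*The variance.* Rotation invariance gives $\mathbb E\nu(B(y,s))\le Cs$. Since $\int g\,dy=Cs^2$, the $L^p(\mathbb P)$ norms satisfy
$$s^{-2}\int\|g(y,s)\|_1^2\,dy\le Cs,\qquad s^{-2}\int\|g(y,s)\|_2^2\,dy\le Cs^\vartheta.$$
The Ornstein–Uhlenbeck variance formula and hypercontractivity [Ch] give
$$\operatorname{Var}F\le\int_0^\infty e^{-t}\iint\|DF(y,s)\|_{1+e^{-t}}^2\,dy\,ds\,dt.$$
Interpolating between $L^1$ and $L^2$, with weight $\theta=\tanh(t/2)$ on $L^1$, we obtain
$$\operatorname{Var}F_\varepsilon\le C\int_0^\infty\frac{e^{-t}\,dt}{\theta+(1-\theta)\vartheta}\le C\log(2\Lambda).$$
The same bound holds for each $\varepsilon'\in[\varepsilon,1]$. Thus $V\le C(1+\sqrt V)$, and $V$ is bounded uniformly in $\varepsilon$.

*Moments.* We can now use Lemma 2.5 with any $A$, taking $\Lambda=\Lambda(A)$. By (2.3),
$$\|DF_\varepsilon\|^2\le C\int_0^1\sup_x\nu(B(x,s))\frac{ds}s\le C_1N_0+C(A),$$
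with $C_1$ independent of $A$. So $\|DF_\varepsilon\|^2$ has bounded exponential moments of all orders. Pisier's inequality [Pis],
$$\mathbb Ee^{t(F-\mathbb EF)}\le\mathbb Ee^{\pi^2t^2\|DF\|^2/8},$$
proves the first assertion.

*Compactness.* Now let $F_\varepsilon=\log\operatorname{Cap}_{a_\varepsilon}(K)$. It is bounded in $L^2$. The upper bound comes from (2.1), and the lower bound from Lemma 2.1(1) applied along a segment joining the plates.

Estimate (2.5) holds for $K$, after discarding boundedly many scales. Let $\mathcal G_r$ be generated by the noise at scales $s>r$. The Gaussian Poincaré inequality gives $\mathbb E\operatorname{Var}(F_\varepsilon\mid\mathcal G_r)\le Cr^\vartheta$.

For $\varepsilon<r$, $\mathbb E[F_\varepsilon\mid\mathcal G_r]$ is a $\gamma$-Lipschitz function of $X_r$, for the supremum norm on a fixed disc. Its value at the zero field is bounded in $\varepsilon$. Along a subsequence these functions converge pointwise, hence in $L^2$. A diagonal argument in $r$ concludes. ∎

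**Definition 2.8.** Let $S$ be bounded and open. A coefficient $a$ is *$\Lambda$-regular in $S$* if:

- **(R1)** whenever $B(x,1)\subset S$ and $N\ge\Lambda$, we have $q_a(x,10r_k)+q_{1/a}(x,10r_k)\le\Lambda$ for at least $N/2$ of the integers $1\le k\le N$;
- **(R2)** $\mathsf C_a(x,r)+\mathsf R_a(x,r)\le\Lambda(r\wedge1)^{-\Lambda}$ whenever $B(x,10r)\subset S$.

A pair $(a,\mu)$ is $\Lambda$-regular if, in addition:

- **(R3)** $\mathsf R_a(x,r)\,\mu(B(x,10r))\le\Lambda(r\wedge1)^{1/\Lambda}$ whenever $B(x,10r)\subset S$, and $\mu(B(x,1/4))\ge1/\Lambda$ whenever $B(x,1)\subset S$.

By Lemma 2.1(3), (R1) gives uniform Hölder estimates for the solutions and potentials listed before that lemma. By (2.1), (R2) gives cutoffs of bounded $a$-energy, and cutoffs of bounded $(1/a)$-energy, between sets at a given distance. Multiplying $a$ and $\mu$ by functions bounded above and below only changes $\Lambda$.

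**Proposition 2.9.** For every $S$, the pair $(a_\varepsilon,M_\varepsilon)$ is $\Lambda_\varepsilon$-regular in $S$ for a tight family $\Lambda_\varepsilon$.

*Proof.* (R1) follows from (2.4). For the other two conditions, (2.1) reduces matters to $O(r^{-2})$ grid points at each dyadic $r\le1$. Separating the fine field gives $\mathbb E[\mathsf C_{a_\varepsilon}(z,r)+\mathsf R_{a_\varepsilon}(z,r)]\le Cr^{-\gamma^2}$. A union bound proves (R2).

Consider $P=\mathsf R_{a_\varepsilon}(z,r)M_\varepsilon(B(z,Cr))$. The factors $e^{\mp\gamma X_{r\vee\varepsilon}(z)}$ cancel. What remains of that field is the exponential of its oscillation, which has bounded moments of all orders.

For $r\ge\varepsilon$, combine (2.2), Lemma 2.3, Proposition 2.7 and Hölder's inequality. For some $p>2/\alpha$,
$$\mathbb EP^p\le Cr^{\alpha p}(1+\log(1/r))^{\beta p}.$$
For $r<\varepsilon$ we have $\mathbb EP^2\le Cr^4$, because $n$ is bounded. In both cases the power of $r$ exceeds $2$, so a union bound gives the first part of (R3). The second part holds because $M$ has full support. ∎

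### 2.4. Approximation and construction of the energy

We start with a deterministic statement.

**Lemma 2.10.** Suppose that $\operatorname{Cap}_{a_n}(K)\to\operatorname{Cap}(K)\in(0,\infty)$ for every condenser. There is $\mathcal E:C_c(\mathbb R^2)\to[0,\infty]$ with the following properties.

1. If $u_n\to u$ uniformly, then $\liminf E_{a_n}(u_n)\ge\mathcal E(u)$. For each $u$ there is a *recovery sequence*: $u_n\to u$ uniformly, $u_n=0$ where $u=0$, and $E_{a_n}(u_n)\to\mathcal E(u)$.
2. If two such limits satisfy $\operatorname{Cap}'\le\kappa\operatorname{Cap}$, then $\mathcal E'\le\kappa\mathcal E$.
3. If $\mathcal E(u)<\infty$, then $a_n|\nabla u_n|^2dx$ has the same weak limit $\Gamma(u)$ for every recovery sequence. The map $\Gamma$ is quadratic. If $w_n\to u$ locally uniformly in an open set $V$, then $\Gamma(u)(V)\le\liminf E_{a_n}(w_n;V)$.
4. For continuous $g$, items 1 and 3 hold for $e^ga_n$, with $\Gamma$ replaced by $e^g\Gamma$.
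5. $\mathcal E(u)>0$ for $u\ne0$. The minimum of $\mathcal E$ under the constraints of $K$ is $\operatorname{Cap}(K)$, whenever it is attained, and the minimizer is unique.

*Proof.* Given $u$ and $\delta$, choose condensers $K^j$, for the $j\ge0$ with $\max u\ge(j+1)\delta$, such that
$$\{u\le j\delta\}\subset K^j_0\subset\{u<j\delta+\delta^2\},\qquad\{u\ge(j+1)\delta\}\subset K_1^j\subset\{u>(j+1)\delta-\delta^2\}.$$
Do the same for $-u$, and let $\Sigma_\delta$ be $\delta^2$ times the sum of all their limiting capacities.

If $u_n\to u$, truncation gives $\liminf E_{a_n}(u_n)\ge(1-4\delta)^2\Sigma_\delta$. Conversely, $\delta$ times the signed sum of the $a_n$-potentials is within $\delta$ of $u$. Its energy tends to $\Sigma_\delta$, since the gaps between the plates are disjoint. Thus $\mathcal E(u)=\lim\Sigma_\delta$ exists, is positive for $u\ne0$, and satisfies items 1 and 2.

Let $u_n$ be a recovery sequence, and let $w_n\to u$ in $V$ with bounded energy. Let $\chi_n$ be the potentials of a condenser with $\overline{K_0^c}\subset V$. Apply item 1 to $u_n+\chi_n(w_n-u_n)$. The term containing $\nabla\chi_n$ is negligible, so convexity yields
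$$\int\chi_na_n|\nabla u_n|^2\le\int\chi_na_n|\nabla w_n|^2+o(1).$$
Hence, along any subsequence where both energy measures converge, the limit for $u_n$ is at most the limit for $w_n$ in $V$. The same comparison, with the weight $e^g$, shows that $u_n$ remains optimal for $e^ga_n$.

It remains to see that the limit measure does not depend on the subsequence. Let $\chi_n$ be the potentials of a condenser with $K_1\supset F$ and $\overline{K_0^c}\subset V$, where $F$ is a compact set. Let $\phi_\delta(t)=\operatorname{dist}(t,\delta\mathbb Z)$. Consider
$$e_\delta(F)=\inf\{\mathcal E(v):v=\phi_\delta(u)\text{ near }F\},$$
which does not depend on any subsequence. Since $|\phi_\delta'|=1$ almost everywhere, $\phi_\delta(u_n)$ has the same energy measure as $u_n$. It is also a recovery sequence: a sequence converging to $\phi_\delta(u)$ can be truncated near $0$ and $\delta/2$ and unfolded into one converging to $u$, without raising its energy.

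Let $\Gamma$ be any subsequential limit. The local comparison gives $e_\delta(F)\ge\Gamma(F)$. For the other direction, take $K_1$ to be a neighborhood of $F$ and use $\min(\phi_\delta(u_n),\delta\chi_n)$. This gives $e_\delta(F)\le\Gamma(\bar V)+C\delta^2$, provided $\chi_n$ converges uniformly. Thus $\Gamma(F)=\lim_\delta e_\delta(F)$. We therefore **assume for items 3 and 4 that the condenser potentials converge uniformly**. This will be arranged before those items are used.

The parallelogram inequality for $\mathcal E$, and for $\Gamma$, follows from item 1, and from the local comparison, applied to $u_n\pm v_n$. Substituting $u\pm v$ gives equality. Item 4 follows from item 3. For item 5, truncating a recovery sequence shows that $\mathcal E(u)\ge\operatorname{Cap}(K)$ for admissible $u$. Equality holds for any uniform limit point of the potentials, which is the only case we use. Uniqueness follows from strict convexity. ∎

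**Theorem 2.11.** For every $\gamma>0$ and every condenser, $\operatorname{Cap}_{a_\varepsilon}(K)$ converges in probability to a limit in $(0,\infty)$, and the potentials converge uniformly in probability.

The proof modifies the field locally. A *shift* is a function
$$f(x)=\int\rho\Big(\frac{x-y}s\Big)s^{-3/2}k_f(y,s)\,dy\,ds,\qquad k_f\in C_c^\infty(\mathbb R^2\times(0,1)).$$
Replacing $W$ by $W+k_f$ adds $f$ to $X_\varepsilon$ for small $\varepsilon$. By the Cameron–Martin formula,
$$\mathbb E[F(W+k_f)D_f]=\mathbb EF(W),\qquad D_f=e^{-W(k_f)-\|k_f\|^2/2}.\tag{2.6}$$
Taking $k_f$ concentrated at small $s$, we can approximate any function in $C_c$ uniformly by shifts, enlarging its support arbitrarily little.

Put $S_j=[-j,j]^2$. Let $Q$ be a square of side $\ell$, with two opposite sides labelled left and right. For $\varepsilon,\varepsilon'\le\ell$, let $b=e^{\gamma X_{\varepsilon,\ell}}$ and $b'=e^{\gamma X_{\varepsilon',\ell}}$. Let $w,w'$ be their potentials in $Q$, with energies $\mathsf c,\mathsf c'$. Given $\delta,\sigma>0$, let $Q^j$ be the closed concentric square at distance $j\sigma\ell$ from $\partial Q$. Call $Q$ *sharp* if:

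- $\mathsf c'\le\mathsf c$ and $\sigma\le\mathsf c\le1/\sigma$;
- at distance at most $5\sigma\ell$ from each of its Dirichlet sides, each of $w,w',w^*$ is within $\delta$ of its value on that side;
- after rescaling $Q$ to side one, $b$ and $b'$ are $(1/\sigma)$-regular in the concentric disc of radius $3$.

By duality, a quarter turn combined with $W\mapsto-W$ sends $(\mathsf c,\mathsf c')$ to $(1/\mathsf c,1/\mathsf c')$. Hence $\mathbb P(\mathsf c'\le\mathsf c)\ge1/2$. By Proposition 2.9, we may fix a small $\sigma=\sigma(\delta)$ such that $Q$ is sharp with probability at least $1/4$, whatever $\varepsilon,\varepsilon'$ are.

The next lemma, proved in Appendix B, says that a bounded shift makes a given potential imitate the potential of a sharp square.

**Lemma 2.12.** Let $\delta<1/10$ and $J,H,p>0$. There are $\ell,\eta>0$, a finite set of shifts, and a finite set of labelled squares of side $\ell$ in $S_3$, with the following property. For all $\varepsilon,\varepsilon'\le\ell$ there is an event of probability at least $1-p$, determined by $W$ on $S_{11}\times(0,1)$, on which:

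1. $|X_\ell|\le1/\eta$ on $S_{10}$, and $D_f\ge\eta$ for each of the shifts.
2. Let $a=e^ga_\varepsilon$ be smooth, with $|g|+|\nabla g|\le H$ on $S_{10}$. Let $u$ be a multiple of the $a$-potential of a condenser whose plates avoid $S_{10}$. Suppose that $E_a(u;S_{10})\le1$ and $E_a(u;S_1)\ge1/J$. Then there are a shift $f$ and a sharp square $Q$ in the given sets, and $\lambda\in[\eta,1/\eta]$, such that
$$E_b(u^f-\lambda w;Q^4)\le40\,\delta\lambda^2\mathsf c.\tag{2.7}$$
Here $u^f$ is the same multiple of the $e^{\gamma f}a$-potential.

*Proof of Theorem 2.11.* Take two sequences $\varepsilon_n,\varepsilon_n'\to0$. By Proposition 2.7, we may assume that all capacities converge almost surely along each. We must show that the limits $\operatorname{Cap}$ and $\operatorname{Cap}'$ agree.

Along indices where the regularity constant is bounded, the potentials are equicontinuous. By Lemma 2.10(1) and (5), they converge there to the unique minimizer. So they converge in probability, by Proposition 2.9. Passing to subsequences, we may assume that all potentials converge uniformly almost surely. All of Lemma 2.10 now applies, and the potentials have asymptotically minimal energy. By (2.6), these statements also hold after any of countably many shifts.

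We record a doubling property. Suppose a finite measure $m$ satisfies $m(B(x,r))\ge r^3$ for small $r$, as it does at $m$-almost every $x$. Then the product of $m(B(x,r_{k-2}))/m(B(x,r_{k+1}))$ over $2\le k\le N$ is $O(r_N^{-9})$. So, with $J_0=100^{100}$ and $N$ large, at least $9N/10$ of the $k\le N$ satisfy
$$0<m(\bar B(z,100r_k))\le J_0\,m(B(z,r_k)),\qquad z=z_k(x).\tag{2.8}$$

*Step 1: the limits are comparable.* Let $u$ be the $\mathcal E$-potential of $K$. Let $m$ be $\Gamma(u)$ plus $t>0$ times Lebesgue measure on a large disc.

Apply Lemma 2.5 with $\varepsilon=0$ to the following event: for infinitely many $n$, the fine fields satisfy $\mathsf R(z,20r_k)\le\Lambda$ at cutoff $\varepsilon_n$ and $\mathsf C(z,10r_k)\le\Lambda$ at cutoff $\varepsilon_n'$. It has high probability by Fatou's lemma. By Lemma 2.1(1) and (2.8), every point near $\operatorname{supp}u$ lies in arbitrarily small discs $B(z,r)$ such that
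$$\mathsf C'(z,10r)\big(\operatorname{osc}_{B(z,20r)}u\big)^2\le Cm(B(z,r)).$$
Here $\mathsf C'$ is the limiting capacity along $\varepsilon_n'$, and $C$ is deterministic.

Choose finitely many disjoint such discs $B(z_i,s_i)$ whose triples cover a neighborhood of $\operatorname{supp}u$. Let $l_i,L_i$ be the extreme values of $u$ on $\bar B(z_i,20s_i)$. Let $\chi_{i,n}$ be the potential defining $\mathsf C_{a_{\varepsilon'_n}}(z_i,10s_i)$. Define
$$y_n(x)=\min\{L_i-(L_i-l_i)\chi_{i,n}(x):x\in B(z_i,20s_i)\},$$
extended by zero. The $i$th term is at least $u$ on $\partial B(z_i,20s_i)$ and at most $u$ on $B(z_i,10s_i)$. So $y_n$ is continuous and in $H^1$. Its energy is at most the sum of the energies of the terms, and it is uniformly close to $u$.

Let $n\to\infty$, then let the radii and $t$ tend to zero. We get $\operatorname{Cap}'(K)\le\mathcal E'(u)\le C\operatorname{Cap}(K)$.

Let $\kappa\ge1$ be the least constant such that, almost surely, $\kappa^{-1}\operatorname{Cap}\le\operatorname{Cap}'\le\kappa\operatorname{Cap}$. Apply Lemma 2.10(2) and (4) after a countable dense family of shifts. This gives $\kappa^{-1}\Gamma\le\Gamma'\le\kappa\Gamma$. Therefore
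$$\Gamma''=\kappa\Gamma-\Gamma'$$
is a nonnegative quadratic form, and $\Gamma''\le\kappa\Gamma\le\kappa^2\Gamma'$. Assume from now on that $\kappa>1$.

*Step 2: a local gain.* Fix $\delta$ with $168\kappa\delta\le(\kappa-1)^2/(16\kappa^2)$, and write $r=r_k$. Let $\mathcal A(z,k)$ be the event that both of the following hold for infinitely many $n$:

- the fine field at cutoff $\varepsilon_n$ satisfies $\mathsf C(z,20r),\mathsf R(z,20r)\le\Lambda$;
- the event of Lemma 2.12, rescaled by $r$, holds around every $y\in r\mathbb Z^2$ with $19r\le|y-z|\le41r$.

This event is local. Choose $\Lambda$, and then the parameters of Lemma 2.12, so that Lemma 2.5 applies. Let $u$ be the limit of the potentials $u_n$ of $K$, and put $\nu=\Gamma(u)/\operatorname{Cap}(K)$. Call $(z,k)$ *useful* if it is good, (2.8) holds for $\nu$, and $\bar B(z,100r)$ avoids the plates. Set
$$I_z(W)=\Gamma''(u)(B(z,100r))/\operatorname{Cap}(K).$$
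We claim that
$$\nu(B(z,r))1_{\{(z,k)\text{ useful}\}}\le C\sum_fI_z(W+k_f)D_f.\tag{2.9}$$
The sum runs over the boundedly many rescaled shifts, and $C$ does not depend on $K$, $z$ or $k$.

At a useful pair, Lemma 2.1(2) and (2.8) show that some square $y+rS_1$ carries a fraction $1/J$ of the energy of $u_n$ in $B(z,100r)$. Here $J$ depends only on $\Lambda$, $J_0$ and the gradient bound. Rescale space, divide the coefficient by $e^{\gamma X_r(y)}$, and normalize $u_n$ so that this last energy is one. Lemma 2.12 then applies for infinitely many $n$.

Pass to a subsequence along which $y,f,Q$ are fixed and $\lambda,\mathsf c$ converge. By (R1), we may assume that $w_n,w'_n$ converge inside $Q$, to $w,w'$. After multiplication by condenser potentials, these limits agree near $Q^3$ with functions of finite energy.

For the next computation, use the energy measures of the coefficients $b,b'$, evaluated on $Q^5$. By Lemma 2.10(3),
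$$\Gamma(w)\le\mathsf c,\qquad\Gamma'(w')\le\mathsf c,\qquad\Gamma(u^f/\lambda-w)\le40\delta\mathsf c.$$
Let $v=(1-s)w+sw'$ with $s=(\kappa-1)/(4\kappa^2)$, and let $v_n$ be a recovery sequence. For $\delta<t<1-\delta$, the set $\{w_n^*=t\}$ joins the left and right sides of $Q^5$. On these sides $v\le\delta$ and $v\ge1-\delta$ respectively. By the coarea formula,
$$\int_{Q^5}|\nabla v_n||\nabla w_n^*|\ge(1-2\delta)^2-o(1).$$
Cauchy–Schwarz gives $\Gamma(v)\ge(1-8\delta)\mathsf c$. On the other hand,
$$\kappa\Gamma(v)=\Gamma'(v)+\Gamma''(v)\le(1-s)\kappa\mathsf c+s\mathsf c+2\Gamma''(w)+2s^2\kappa^2\mathsf c.$$
Also $\Gamma''(w)\le2\Gamma''(u^f/\lambda)+80\kappa\delta\mathsf c$. Combining these bounds,
$$4\Gamma''(u^f/\lambda)\ge\Big(\frac{(\kappa-1)^2}{8\kappa^2}-168\kappa\delta\Big)\mathsf c\ge\frac{(\kappa-1)^2}{16\kappa^2}\,\sigma.$$
The normalized shifted coefficient is comparable to $b$ on $Q$, and the shift changes $\operatorname{Cap}(K)$ by a bounded factor. Undoing the normalization proves (2.9).

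*Step 3: summing the gains.* Let $G\ge0$ be bounded and $\mathcal G_{r_{k_0}}$-measurable. For $k\ge k_0$ the shifts in (2.9) do not change $G$. The discs $B(z,100r_k)$ have bounded overlap, and
$$\Gamma''(u)(\mathbb R^2)\le\kappa\operatorname{Cap}(K)-\operatorname{Cap}'(K).$$
So (2.6) and (2.9) give
$$\mathbb E\big[G\,\nu\{x:(z_k(x),k)\text{ useful}\}\big]\le C\,\mathbb E\Big[G\Big(\kappa-\frac{\operatorname{Cap}'(K)}{\operatorname{Cap}(K)}\Big)\Big].$$
The measure $\nu$ does not charge the plates, because $u_n$ has only a fraction $2t$ of its energy outside $\{t<u_n<1-t\}$. Thus, at $\nu$-almost every $x$, the useful scales have lower density at least $4/5$.

Average over $k$ and apply Fatou's lemma. The right side is then at least $\frac45\mathbb EG$. Since $k_0$ and $G$ are arbitrary, $\operatorname{Cap}'\le(\kappa-c)\operatorname{Cap}$ almost surely, with $c>0$ independent of $K$. The same holds with the two sequences exchanged. This contradicts the minimality of $\kappa$, so $\kappa=1$. ∎

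We write $\mathcal E$ and $\Gamma$ for the unique limits. They are functions of $W$.

### 2.5. Potential of the speed measure

For a measure $\mu$ with smooth positive density, the diffusion of $(a,\mu)$ has generator $(d\mu/dx)^{-1}\nabla\cdot a\nabla$. Let $G_V$ be the Dirichlet Green function of $-\nabla\cdot a\nabla$ in $V$, and let $\tau_V$ be the exit time from $V$. The next proposition takes the place of the potential estimate of [GRV].

**Proposition 2.13.** Let $(a,\mu)$ be $\Lambda$-regular in $S$. There are $c,C>0$, depending only on $\Lambda$ and $S$, such that:

1. If $x\in V\subset B(x,s)$ and $B(x,4s)\subset S$, the norms of $G_V(x,\cdot)$ in $L^1(\mu)$ and $L^{1+c}(\mu)$ are at most $Cs^c$.
2. If $B(x,10)\subset S$, the diffusion started at $x$ satisfies $\tau_{B(x,1)}>c$ with probability at least $c$.

*Proof.* We may take $V=B(x,s)$. Write $G=G_V(x,\cdot)$, extended by zero, and $s_j=(4/5)^js$. Let $m_j$ be the maximum of $G$ on $\partial B(x,s_j)$, attained at $y_j$.

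The set $\{G\ge m_j\}$ joins $y_j$ to $x$. The set $\{G\le m_{j-1}\}$ contains the complement of $B(x,s_{j-1})$. Both therefore cross the annulus at $(y_j,s_j/4)$. The truncation of $G$ between these two levels has energy $m_j-m_{j-1}$. By Lemma 2.1(1), $m_j-m_{j-1}\le R_j:=\mathsf R_a(y_j,s_j/4)$. Hence
$$G\le\sum_{j\ge1}R_j1_{B(x,s_{j-1})}.$$
Since $B(x,s_{j-1})\subset B(y_j,10s_j/4)$, conditions (R2) and (R3) give, for $\theta\ge0$,
$$R_j^{1+\theta}\mu(B(x,s_{j-1}))\le Cs_j^{1/\Lambda-\theta\Lambda}.$$
Sum the norms, with $\theta=0$ and with $\theta$ small, to get item 1.

For item 2, take $s=1$ and let $m$ be the maximum of $G$ on $\partial B(x,1/4)$. Testing the equation of $G$ against the potential at $(x,1/4)$ gives $1\le m\,\mathsf C_a(x,1/4)$. Lemma 2.1(3) along that circle, and then the minimum principle, give $G\ge c$ on $B(x,1/4)$.

So the mean exit time from $x$ is bounded below. By item 1, the mean exit time from any point is at most $C$. The Markov property bounds the former by $t+C\,P_x(\tau_{B(x,1)}>t)$, and we take $t$ small. ∎

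Let $\mu_\varepsilon=e^{\gamma h}M_\varepsilon$, and let $P^\varepsilon_x$ be the law of the diffusion of $(e^{\gamma h}a_\varepsilon,\mu_\varepsilon)$. Its generator is
$$n(\varepsilon)^{-1}\big(\Delta+\gamma\nabla(X_\varepsilon+h)\cdot\nabla\big).$$
By scaling, the random family $(P_x^\varepsilon)_x$ is distributed as the family of quenched laws of $(\varepsilon Y_{tT_\varepsilon})_{t\ge0}$ with $Y_0=x/\varepsilon$.

**Lemma 2.14.** For bounded $S$, there are $c>0$ and a tight family $N_\varepsilon$ such that
$$\sup_{x\in S}P_x^\varepsilon(\tau_{B(x,r_j)}<c\,r_N^\alpha)\le(1-c)^{N/2-j}\qquad(j\ge0,\ N\ge N_\varepsilon).\tag{2.10}$$
Moreover, for each $T$, the variable $e_\varepsilon(R,T)=\sup_{|x|\le T}P_x^\varepsilon(\tau_{B(0,R)}\le T)$ tends to zero in probability as $R\to\infty$, uniformly in $\varepsilon$.

*Proof.* Apply Lemma 2.5 to the event that the rescaled fine field, with its measure, is $\Lambda$-regular in $\{3<|y|<97\}$. Discard the scales with $r_k\sup|\nabla h|>1$ near $S$, whose number is tight.

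Let $k>j$ be a remaining good scale. The process must hit $\partial B(z_k(x),50r_k)$ before leaving $B(x,r_j)$. By Proposition 2.13(2), it then stays within $r_k$ of the hitting point, with probability at least $c$, for a time
$$c\,r_k^2\,n(\varepsilon)/n(1\wedge\varepsilon/r_k)\ge c\,r_k^\alpha.$$
These trials take place one after another as $k$ decreases. The strong Markov property gives (2.10).

Shrinking space by $R$ replaces $\varepsilon$ by $\varepsilon/R$ in law. By (2.2), it replaces $T$ by at most $TR^{-\alpha}(1+\log R)^\beta$. The second assertion thus follows from (2.10). ∎

### 2.6. Definition of the limiting diffusion

We view $P^\varepsilon$ as a continuous map from $\mathbb R^2$ to the probability measures on $C(\mathbb R_+,\mathbb R^2)$. Such maps carry the topology of locally uniform convergence. Put $\mu=e^{\gamma h}M$.

**Theorem 2.15.** For every $\gamma>0$, the triple $(W,\mu_\varepsilon,P^\varepsilon)$ converges in law to $(W,\mu,P)$, where $P$ is a function of $(W,\mu)$. For $\gamma\le2$ the convergence holds in probability.

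Almost surely, $(P_x)_{x\in\mathbb R^2}$ is a conservative strong Markov process with continuous paths. It is symmetric with respect to $\mu$, and its semigroup preserves $C_b(\mathbb R^2)$.

*Proof.* By Theorems 2.2 and 2.11, the following converge jointly in law: $W$, $h$, $M_\varepsilon$, and all condenser capacities and potentials. Adjoin the regularity constants and the $N_\varepsilon$ for discs of integer radius, and the $e_\varepsilon(R,T)$ for integer $R,T$. All of these are tight.

Given a sequence $\varepsilon_n\to0$, pass to a subsequence and to a Skorokhod representation in which they all converge almost surely. The rest of the argument is deterministic.

*Potentials converge uniformly.* Fix $D=B(0,R)$. For $\varphi\in C_0(D)$, let
$$G_n\varphi(x)=\int G^n_D(x,y)\varphi(y)\,\mu_{\varepsilon_n}(dy).$$
These functions are uniformly bounded by Proposition 2.13. On $D\cap B(x,s)$, the same proposition writes $G_n\varphi$ as a function of size $O(s^c)$ plus a bounded solution of the homogeneous equation that vanishes on $\partial D$. Hence (R1) makes the family equicontinuous on $\bar D$.

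Each $G_n\varphi$ solves the usual minimization problem. By Lemma 2.10(1) and (4), every uniform limit point minimizes
$$u\longmapsto\int e^{\gamma h}\,d\Gamma(u)-2\int\varphi u\,d\mu\tag{2.11}$$
among continuous functions of finite energy that vanish off $D$. The second term passes to the limit even when $\mu$ has atoms, because the convergence is uniform. The functional is strictly convex, so $G_n\varphi$ converges uniformly.

*Killed processes converge.* The resolvents $R^n_\lambda$ on $C_0(D)$ have norm at most $\sup_n\|G_n\|$, and $R_0^n=G_n$. Successive Neumann expansions show that they converge strongly for every $\lambda\ge0$. By (2.10),
$$\sup_n\|\lambda R_\lambda^n\varphi-\varphi\|_\infty\to0\qquad\text{as }\lambda\to\infty.$$
So the limiting resolvent has dense range. By the Trotter–Kato theorem, the killed semigroups converge to a Feller semigroup on $C_0(D)$.

Convergence of Feller semigroups and of starting points implies convergence in Skorokhod space [Kal, Theorem 19.25]. We apply this in the one-point compactification of $D$. The approximating paths are continuous there, hence so are the limiting paths.

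*Removing the killing.* Lemma 2.14 and monotonicity in $R$ give $\lim_R\lim_ne_{\varepsilon_n}(R,T)=0$. Therefore $P^{\varepsilon_n}_{x_n}$ converges on $C(\mathbb R_+,\mathbb R^2)$ whenever $x_n\to x$. Its limit $P_x$ is determined by the minimizers of (2.11), and thus by $(W,\mu)$. This identifies the limit law independently of the subsequence.

The convergence is locally uniform in $x$. So $P_x$ is continuous in $x$, and the Markov property and symmetry pass to the limit. Continuity in $x$ and continuity of paths give the strong Markov property. For $\gamma\le2$ the limit is a function of $W$ alone, so joint convergence with $W$ implies convergence in probability. ∎

### 2.7. Main properties: freezing and localization

Let $Z$ be the process of law $P$. Let $\mathbf Q_t$ be the quenched law of $Y_t$ in (1.1), with $Y_0=0$.

**Theorem 2.16.**

1. Almost surely, $P_x(Z_t\in\cdot)\ll\mu$ for all $x$ and all $t>0$. For $\gamma>2$, all these laws are therefore carried by one countable set.
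2. Under the annealed law, $|Y_t|/(t^{1/\alpha}(\log t)^{\beta/\alpha})$ converges in distribution to a variable in $(0,\infty)$.
3. Let $\gamma>2$ and $\eta>0$. There is $N$ such that, for all large $t$, with probability at least $1-\eta$, some $N$ unit squares carry $\mathbf Q_t$-mass at least $1-\eta$.
4. For $\gamma\le2$, $\sup_x\mathbf Q_t(B(x,1))\to0$ in probability.

*Proof.* Let $\mathcal L$ be the generator of $P^\varepsilon$ killed outside $D=B(0,R)$. Let $q$ be conjugate to the exponent $1+c$ of Proposition 2.13. A symmetric sub-Markov semigroup is analytic on $L^q$, with $\|\mathcal Le^{t\mathcal L}\|_{q\to q}\le C_q/t$ [Da, Theorem 1.4.2]. Writing $e^{t\mathcal L}=(-\mathcal L)^{-1}(-\mathcal L)e^{t\mathcal L}$ and using Proposition 2.13(1), we get
$$P_x^\varepsilon(Z_t\in A,\ t<\tau_D)\le Ct^{-1}\mu_\varepsilon(A\cap D)^{1/q}.\tag{2.12}$$
For fixed $R$, the constants $C$ and $q$ are tight in $\varepsilon$.

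Apply (2.12) to small open neighborhoods of a compact $\mu$-null set, in the representation used above. Let $n\to\infty$, shrink the neighborhoods, and let $R\to\infty$. This proves item 1.

For large $t$, choose $\varepsilon$ with $T_\varepsilon=t$. Then
$$\varepsilon^{-1}\sim t^{1/\alpha}(\alpha^{-1}\log t)^{\beta/\alpha},$$
and $\varepsilon Y_t$ converges in law to $Z_1$. Almost surely $\mu(\{0\})=0$, so $Z_1\ne0$ by item 1. This proves item 2.

For item 3, choose $R$ so that $e_\varepsilon(R,1)<\eta/2$ with high probability. Apply (2.12) at time one to the set $U_{\varepsilon,\delta}$ of Lemma 2.4, with $S=D$. For small $\delta$, the right side is below $\eta/2$ with high probability, uniformly in $\varepsilon$. The remaining $\varepsilon$-squares meeting $D$ each have $M_\varepsilon$-mass greater than $\delta$, so their number is tight. They become unit squares when the scaling is undone.

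For $\gamma\le2$ the measure $\mu$ has no atoms. Hence $\sup_x\mu_\varepsilon(B(x,\varepsilon)\cap D)\to0$ in probability, and item 4 follows from (2.12) and Lemma 2.14. ∎

## Appendix A. The crossing estimate

We prove Lemma 2.6, adapting the conformal coupling of [DF, DDDF].

Let $\mathsf c(a)$ be the conductance of the unit disc between its left and right quarter arcs. By duality and symmetry, $\mathbb P(\mathsf c(a_\varepsilon)\le1)\ge1/2$.

Let $N$ be a continuous centered Gaussian field, independent of $a$, with bounded variance. Testing with the $a$-potential gives $\mathbb E[\mathsf c(ae^N)\mid a]\le C\mathsf c(a)$. The dual problem gives the same inequality for $1/\mathsf c$. Thus
$$\log\mathsf c(ae^N)-\log\mathsf c(a)\quad\text{is tight, uniformly for a given variance bound.}\tag{A.1}$$

Let $\Phi$ be conformal and $L$-bi-Lipschitz on a disc $U$ containing the closed unit disc. Fix a small $s_0>0$. The map $(y,s)\mapsto(\Phi(y),s|\Phi'(y)|)$ preserves $s^{-3}dy\,ds$. It pulls $W$ back to a white noise $\tilde W$ on $U\times(L\varepsilon,s_0)$. On the unit disc we can therefore write
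$$X_\varepsilon(\Phi(x))=\int_{U\times(L\varepsilon,s_0)}\rho\Big(\frac{\Phi(x)-\Phi(y)}{s\,\Phi'(y)}\Big)\frac{\tilde W(dy,ds)}{s^{3/2}}+N(x),$$
with $N$ independent of the integral. We used here that $\rho$ is radial.

The kernel differs from $\rho((x-y)/s)$ by $O(s)$. The difference is supported in $|x-y|\le Cs$ and is $C/s$-Lipschitz in $x$. Comparing variances shows that $N$ has bounded variance.

Replacing the kernel by $\rho((x-y)/s)$ changes the integral by a Gaussian field of bounded variance. Its increments have variance at most
$$C\int_0^1\min(s^2,|x-x'|^2/s^2)\frac{ds}s\le C|x-x'|,$$
so its supremum is tight. The new integral becomes a copy of $X_\varepsilon$ after adding an independent field of bounded variance. Two uses of (A.1) give
$$\mathbb P(\mathsf c(a_\varepsilon\circ\Phi)\le C_\Phi)\ge1/4.\tag{A.2}$$

A capacity or conductance equals the weighted modulus of the connecting curves. This is the infimum of $\int a\varrho^2$ over densities $\varrho$ giving each curve length at least one. The modulus is subadditive and conformally invariant, and it can only increase on passing to subcurves.

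Every curve crossing $\{1<|x|<2\}$ contains a short-way crossing of one of finitely many rectangles. For each rectangle, take a concentric ellipse that is narrower and longer. The crossing contains a curve in the ellipse joining two fixed disjoint boundary arcs.

Cut these arcs into finitely many small pieces. For each pair of pieces, some Riemann map $\Phi_i$ onto the ellipse sends the left and right quarter arcs onto arcs containing them. It extends conformally past the unit circle. Hence
$$\mathsf C_{a_\varepsilon}(0,1)\le\sum_{i=1}^m\mathsf c(a_\varepsilon\circ\Phi_i).$$
The events in (A.2) are decreasing, and $X_\varepsilon$ has nonnegative covariance. By Pitt's correlation inequality [Pit], they all hold with probability at least $4^{-m}$. ∎

## Appendix B. Steering a current through a square

We prove Lemma 2.12. Short-circuiting a level line of $u$ costs little energy, and so does insulating a flow line. We use two level lines as terminals, and connect them to a sharp square by wires that run along a flow line.

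Restrict to the event that $a_\varepsilon$ is $\Lambda$-regular in the interior of $S_{10}$, with $\Lambda$ large. Write $a\nabla u=\nabla^\perp v$ on $S_{10}$. Then $v$ solves the equation with coefficient $1/a$, with the same energy as $u$. By Lemma 2.1, $u$ and $v$ have bounded oscillation and a fixed modulus of continuity on $S_7$.

Below, cutoffs that modify $u$ have bounded $a$-energy, and cutoffs that modify $v$ have bounded $(1/a)$-energy. Constants $C$ depend only on $\Lambda$, $H$ and $J$.

**A flow line and two level lines.** For a regular value $t$ of $v$, the components of $\{v=t\}$ in the interior of $S_2$ are arcs reaching $\partial S_2$. The function $u$ is monotone along each of them. Let $N(t)$ count the arcs that meet $S_1$, and let $I$ be the supremum of the increments of $u$ along all such arcs. With a cutoff $\chi$ between $S_1$ and $S_2$, the coarea formula gives
$$\frac1J\le\int_{S_1}|\nabla u||\nabla v|\le I\int N(t)\,dt\le I\int|\nabla\chi||\nabla v|\le CI.$$
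Thus some arc in $S_2$ with $v=t$ joins regular levels $s_1<s_2$ of $u$, where $s_2-s_1\ge\delta_0:=1/(2CJ)$. By the maximum principle, the level lines of $u$ through its endpoints reach $\partial S_5$.

Let $j>0$ be small, to be fixed below, and put $\omega=j^2<\delta_0/4$. Let $F$ be truncation to $[-\omega,\omega]$. With cutoffs $\chi,\chi'$ between $S_6$ and $S_7$, set
$$\hat u=u-\chi\,\big(F(u-s_1)+F(u-s_2)\big),\qquad\hat v=v-\chi'F(v-t).$$
Testing the equations against $\chi F(u-s_i)$ and $\chi'F(v-t)$ gives
$$E_a(\hat u-u)+E_{1/a}(\hat v-v)\le C\omega.\tag{B.1}$$

Choose a small $d$, with $1/d$ an integer, such that $u$ and $v$ oscillate by at most $\omega$ on discs of radius $10d$ centered in $S_6$. Approximate the three curves within $2d$ by paths of $d\mathbb Z^2\cap S_5$. From their union extract a simple crosscut $\pi$ of $S_5$, made of consecutive pieces $\pi_1,\pi_0,\pi_2$. On the $8d$-neighborhoods of these pieces we have, respectively,
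$$\hat u=s_1+\omega,\qquad\hat v=t,\qquad\hat u=s_2-\omega.$$
The first and last neighborhoods are disjoint. So $\pi_0$ has an edge at distance at least $2d$ from $\pi_1\cup\pi_2$.

**The square.** Along the middle third of each lattice edge near $S_2$, place squares of side $\ell\ll d$, with centers $10\ell$ apart. Their left and right sides are perpendicular to the edge. They are sharp independently, each with probability at least $1/4$.

Fix $\ell$ so small that, with high probability, every such edge has a sharp square. Restrict to this event, and to a high-probability bound on $\|X_\ell\|_{C^1(S_{10})}$. Let $Q$ be a sharp square on the edge found above, labelled so that $\pi$ enters it from the left. Put $\varrho=\sigma\ell$. Let $\bar w,\bar w^*$ be the truncations of $w,w^*$ to $[\delta,1-\delta]$.

**A trial potential and a trial current.** Let $P_1$ be the part of $\pi$ before $Q$, together with the strip of $Q$ within $3\varrho$ of its left side. Define $P_2$ in the same way on the right. Choose two functions with values in $[\delta,1-\delta]$:

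- $w_0$ equals $\delta$ within $2\varrho$ of $P_1$, and $1-\delta$ within $2\varrho$ of $P_2$;
- $v_0$ is defined on $S_5$. Beyond distance $\varrho/2$ from $\pi$, it equals $\delta$ on one side of $\pi$ and $1-\delta$ on the other, matching the values of $\bar w^*$ on its Dirichlet sides.

Using cutoffs between $Q^2$ and $Q^1$, glue $\bar w$ into $w_0$ and $\bar w^*$ into $v_0$. Call the results $w_1$ and $v_1$. By (R2), all choices can be made so that $E_a(w_1;S_5)$ and $E_{1/a}(v_1;S_5)$ are bounded in terms of the parameters fixed so far.

Let $\chi_0$ be a cutoff between the $d$- and $2d$-neighborhoods of $\pi_0$. Let $\chi_1$ be a cutoff between $S_3$ and $S_4$, with $E_{1/a}(\chi_1)\le C$. Put
$$\lambda=\frac{s_2-s_1-2\omega}{1-2\delta}\in[\delta_0/2,C],$$
$$\tilde u=\hat u+\chi_0\big(s_1+\omega+\lambda(w_1-\delta)-\hat u\big),\qquad\tilde v=\hat v+j\chi_1v_1.$$
Let $V_+$ be the set of points outside $Q^3$ within $\varrho$ of $P_1\cup P_2$. Let $V_-$ be the set of the other points outside $Q^3$ within $2d$ of $\pi_0$. By sharpness and the construction:

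- on $Q^3$, $\nabla\tilde u=\lambda\nabla\bar w$ and $\nabla\tilde v=j\nabla\bar w^*$;
- within $\varrho/2$ of $V_+$, $\nabla\tilde u=0$;
- within $\varrho/2$ of $V_-$, $\nabla\tilde v=0$;
- outside $Q^3\cup V_+\cup V_-$, $\tilde u=\hat u$ and $\nabla\tilde v=\nabla\hat v+jv_1\nabla\chi_1$.

**The new coefficient.** Choose $f_0$, supported within $d$ of $\pi_0$ and with bounded Lipschitz norm, such that
$$e^{f_0}a=\frac{j}{\lambda\mathsf c}\,b\qquad\text{on }Q.$$
Let $g_\pm=(1-4\operatorname{dist}(\cdot,V_\pm)/\varrho)_+$ and $f_T=f_0+T(g_+-g_-)$. Note that $f_T=f_0$ on $Q^4$. For a coefficient $\tilde a$, define
$$\operatorname{Err}(\tilde a)=\int_{S_8}\tilde a^{-1}\,|\tilde a\nabla\tilde u-\nabla^\perp\tilde v|^2.$$
By the second and third properties above, the integrand for $e^{f_T}a$ is at most $e^{-T(g_++g_-)}$ times the integrand for $e^{f_0}a$.

On $Q^3$ the latter equals
$$\frac{j\lambda}{\mathsf c}\,b|\nabla w|^2\big(1_{\delta<w<1-\delta}-1_{\delta<w^*<1-\delta}\big)^2,$$
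whose integral is at most $4\delta j\lambda$. Outside $Q^3\cup V_+\cup V_-$, its integral is at most $C(\omega+j^2)$, by (B.1). Therefore
$$\operatorname{Err}(e^{f_T}a)\le4\delta j\lambda+2Cj^2+C'e^{-T}.$$
Here $C$ does not depend on $j$, $d$ or $\ell$, and $C'$ does not depend on $T$. Fix $j$ with $4Cj\le\delta\delta_0$, which determines $d$ and $\ell$. Then fix $T$ so that the total is at most $6\delta j\lambda$.

The possible functions $f_T$ are supported in $S_6$, and are uniformly bounded and uniformly Lipschitz. A deterministic finite set of shifts supported in $S_8$ thus approximates every $f_T/\gamma$ to any prescribed accuracy. Since $\tilde u$ and $\tilde v$ have bounded energies, one of these shifts $f$ gives a coefficient $\tilde a=e^{\gamma f}a$ with
$$\operatorname{Err}(\tilde a)\le8\delta j\lambda,\qquad\tilde a\ge\frac{j}{2\lambda\mathsf c}\,b\quad\text{on }Q^4.$$

**Conclusion.** We use the Prager–Synge identity. The function $\tilde u-u^f$ vanishes on the plates. Its gradient is orthogonal to $\tilde a\nabla u^f$. It is also orthogonal to the current $a\nabla u+\nabla^\perp(\tilde v-v)$, which equals $\tilde a\nabla\tilde u$ outside $S_8$. Cauchy–Schwarz gives $E_{\tilde a}(\tilde u-u^f)\le\operatorname{Err}(\tilde a)$. Hence
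$$E_b(u^f-\lambda\bar w;Q^4)\le16\delta\lambda^2\mathsf c.$$
Since $E_b(w-\bar w;Q)=2\delta\mathsf c$, inequality (2.7) follows.

Finally, decrease $\eta$ so that $D_f\ge\eta$ for all the finitely many shifts, with high probability. Every event used is determined by $W$ on $S_{11}\times(0,1)$, and their total failure probability can be made less than $p$. ∎
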